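\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\def\sumflat{\sideset{}{^\flat}\sum}
\def\sumstar{\sideset{}{^*}\sum}
\def\LL{\mathcal L}
\def\R{\mathbb R}
\def\supp{\operatorname{supp}}
\def\diag{\operatorname{diag}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\begin{document}

\title{A lower bound for the tenth power moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent According to Keating and Snaith \cite{KS}, the $2k$-th moment of a
unitary family of $L$-functions is governed by the integer
$$
g_k=(k^2)!\prod_{j=0}^{k-1}\frac{j!}{(k+j)!}.
$$
The first five values are $1$, $2$, $42$, $24024$ and $701149020$. For the
zeta-function only the first two have been confirmed, by Hardy and Littlewood
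and by Ingham. More is known for the Dirichlet characters of conductor at most
$Q$. With a short average on the critical line, Conrey, Iwaniec and
Soundararajan \cite{CIS} found the number $42$ in this family. Chandee and Li
\cite{CL} found $24024$ assuming the Generalized Riemann Hypothesis. Chandee,
Li, Matom\"aki and Radziwi\l\l\ later removed that hypothesis \cite{CLMR1}, and
removed the short average from the sixth moment \cite{CLMR2}.

Where no asymptotic formula is available, one may test the prediction through
explicit lower bounds. For $\zeta(s)$ this was done by Conrey and Ghosh
\cite{CG} and by Soundararajan \cite{Sou}. Recently Durkan and Page \cite{DP}
obtained $34.4$ in place of $g_3$, and $6484$ in place of $g_5$. In this paper
we take up the tenth moment of Dirichlet $L$-functions, and we prove
unconditionally a lower bound within one per cent of the prediction.

For an even primitive character $\chi \pmod q$ put
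$$
\Lambda(\tfrac12+s,\chi)=\Big(\frac q\pi\Big)^{s/2}
\Gamma\Big(\frac14+\frac s2\Big)L(\tfrac12+s,\chi),
$$
so that $\Lambda(\frac12+s,\chi)=\epsilon_\chi\Lambda(\frac12-s,\overline\chi)$
with $|\epsilon_\chi|=1$. As in \cite{CIS}, the symbol $\flat$ restricts a sum
to these characters, and there are $\phi^\flat(q)$ of them. A star restricts a
sum to primitive characters or to reduced residues. Let
$$
\mathcal B_p=\sum_{r\ge0}\frac{d_k(p^r)^2}{p^r},\qquad
a_k(q)=\prod_p\Big(1-\frac1p\Big)^{k^2}\mathcal B_p\cdot
\prod_{p\mid q}\mathcal B_p^{-1}.
$$
The prediction (see \cite{CFKRS}) reads as follows.

\begin{conjecture} Fix $k$ and $t$. As $q\to\infty$ with
$q\not\equiv2\pmod 4$,
$$
\sumflat_{\chi\bmod q}|L(\tfrac12+it,\chi)|^{2k}\sim
g_k\,a_k(q)\phi^\flat(q)\frac{(\log q)^{k^2}}{(k^2)!}.
$$
\end{conjecture}

Our main theorem is stated in \S2. It has the following consequence.

\begin{corollary}\label{cor} For all sufficiently large $Q$,
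\begin{align*}
\sum_{q\le Q}\ \sumflat_{\chi\bmod q}&\int_{-\infty}^\infty
|\Lambda(\tfrac12+it,\chi)|^{10}\,dt\\
&\ge 0.99\cdot701149020\sum_{q\le Q}a_5(q)\phi^\flat(q)
\frac{(\log q)^{25}}{25!}
\int_{-\infty}^\infty\Big|\Gamma\Big(\frac14+\frac{it}2\Big)\Big|^{10}dt.
\end{align*}
\end{corollary}

This falls short of an asymptotic formula. We do not reach the last one per
cent, and we prove no upper bound. We also need the integral over $t$, which we
have not been able to remove either here or from the eighth moment.

The family has about $Q^2$ members, while $L(\frac12+it,\chi)^5$ is a sum of
about $Q^{5/2}$ terms. Thus the tenth moment is the first even moment beyond the
range of Huxley's large sieve bounds \cite{Hux}. Truncations of $L^k$ at length
$Q^c$ were studied by Rodgers and Soundararajan \cite{RS}, who treated
$c<1+2/k$ unconditionally and $c<2$ on the Lindel\"of hypothesis, and by Baluyot
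and Turnage-Butterbaugh \cite{BTB} on the same hypothesis. For $k=5$, however,
most of the predicted mass lies in $2<c<3$.

We reach that range in three steps. First, we keep the ten variables of
summation separate, and apply the functional equation only to the long ones.
Outside a small set of configurations this brings both lengths below $Q^2$.
Second, we alter the coefficients, with negligible effect on the character sums,
so that their exponential sum has no main term on the major arcs. The tool for
this is the Vandermonde differential operator. Afterwards there are no
off-diagonal main terms at all, and the constant $g_k$ comes from the diagonal
through Cauchy's determinant. Third, the major arcs need to be estimated on only
one side of the inner product. Usually one side has a very short variable, and
then the eighth moment can replace the Lindel\"of hypothesis.

Several of the underlying ideas are borrowed. Bounding a moment from below by
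correlating it with a Dirichlet polynomial is the method of \cite{CG} and
\cite{Sou}. The link between averages over $q$ and minor arcs is used by Harper
and Soundararajan \cite{HS}, and subtracting a major arc model from the
coefficients appears in work of Vaughan and of de la Bret\`eche and Fiorilli
\cite{BF}. Our use of the Vandermonde operator is a continuous version of the
expansion in Schur functions found in \cite{BG}, \cite{KRRR} and \cite{Saw}.

\section{The moments with weights}

\noindent Fix $k\ge4$ and put $\LL=\log Q$. Fix non-zero smooth functions
$\Psi,\Phi\ge0$, such that $\Psi$ is supported in $[1,2]$, and such that $\Phi$
and its Fourier transform are both $O(e^{-ct^2})$ for some $c>0$. For functions
$A,B$ of $(\chi,t)$ define
$$
\langle A,B\rangle=\frac1{\mathcal N}\sum_q\Psi\Big(\frac qQ\Big)
\sumflat_{\chi\bmod q}\int_{-\infty}^\infty
A(\chi,t)\overline{B(\chi,t)}\,\Phi(t)\,dt,
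$$
and $\|A\|^2=\langle A,A\rangle$, where
$$
\mathcal N=\LL^{k^2}\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)a_k(q)
\int_{-\infty}^\infty\Phi(t)\,dt\asymp Q^2\LL^{k^2}.
$$
A quantity is \emph{negligible} if it is $O_A(Q^{-A})$ for every $A$. The range
$|t|>\LL$ always contributes a negligible amount. Limits are taken as
$Q\to\infty$, and $\epsilon$ is an arbitrarily small positive number, not always
the same.

A \emph{weight} is a fixed smooth function of compact support. For a weight $W$
on $\R^k$ let
$$
\lambda_W(n)=\sum_{n_1\cdots n_k=n}
W\Big(\frac{\log n_1}{\LL},\dots,\frac{\log n_k}{\LL}\Big),\qquad
D_W(\chi,t)=\sum_{n\ge1}\frac{\lambda_W(n)\chi(n)}{n^{1/2+it}}.
$$
These depend only on the symmetrization of $W$, and only on its values in
$\R_+^k=[0,\infty)^k$. We use the same notation with fewer variables.

Put $\Delta(u)=\prod_{l<m}(u_l-u_m)$ and $C_k=1!\,2!\cdots k!$. For $g$ in the
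unitary group $U(k)$, let $u^g\in\R^k$ be the vector of diagonal entries of
$g\diag(u)g^{-1}$. Using Haar probability measure, we define a measure $\nu$ on
$[0,1]^k\times[0,1]^k$ by
\begin{equation}\label{nu}
\int H\,d\nu=\frac{k!}{C_k^2}\int_{[0,1]^k}\Delta(u)^2
\int_{U(k)}\int_{U(k)}H(u^g,u^h)\,dg\,dh\,du.
\end{equation}
By Selberg's integral its total mass is $g_k/(k^2)!$; compare \cite[\S1]{RS}.

Write $S(u)=u_1+\dots+u_k$, and let $\sigma(u)$ be the sum of the $k-4$ smallest
coordinates of $u$. For $0\le j\le k$, the \emph{$j$-swap} of a pair $(x,y)$ is
the pair
$$
x'=(1-y_1,\dots,1-y_j,x_{j+1},\dots,x_k),\quad
y'=(1-x_1,\dots,1-x_j,y_{j+1},\dots,y_k).
$$
If $S(x)=S(y)$ then $S(x')=S(y')$. We call $(x,y)\in[0,1]^k\times[0,1]^k$
\emph{admissible} if either $S(x)\ne S(y)$, or, after reordering the coordinates
of $x$ and those of $y$, some $j$-swap satisfies
\begin{equation}\label{adm}
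S(x')+\min(\sigma(x'),\sigma(y'))<2.
\end{equation}

\begin{theorem}\label{main} Let $W$ and $W'$ be weights on $\R^k$. Suppose that
$(x,y)$ is admissible whenever $x\in[0,1]^k\cap\supp W$ and
$y\in[0,1]^k\cap\supp W'$. Then
\begin{equation}\label{goal}
\langle D_W,D_{W'}\rangle\to\int W(x)\overline{W'(y)}\,d\nu(x,y).
\end{equation}
\end{theorem}

The polynomials here may be much longer than $Q^2$. We deduce Corollary
\ref{cor} in \S9.

We quote two mean value estimates. Write $\widehat b(\theta)=\sum_nb_ne(n\theta)$.
The large sieve \cite{MV} says that, if $b_n$ is supported on $|n|\le N$ and the
points $\theta_r$ are $\delta$-spaced modulo $1$, then
$\sum_r|\widehat b(\theta_r)|^2\ll(N+\delta^{-1})\sum|b_n|^2$. Hence
\begin{equation}\label{LS}
\sum_{\substack{q\le X\\ d\mid q}}\ \sumstar_{\chi\bmod q}
\Big|\sum_nb_n\chi(n)\Big|^2
\le\sum_{\substack{q\le X\\ d\mid q}}\ \sumstar_{h\bmod q}
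\Big|\widehat b\Big(\frac hq\Big)\Big|^2
\ll\Big(N+\frac{X^2}d\Big)\sum_n|b_n|^2.
\end{equation}
In particular, if $S\le2$ on $\R_+^k\cap\supp W$, then uniformly in $W$,
\begin{equation}\label{LSW}
\|D_W\|^2\ll\LL^{-k^2}\sum_n\frac{|\lambda_W(n)|^2}n\ll\sup|W|^2.
\end{equation}
The second estimate \cite[Proposition 3.2]{CLMR1} is that, for $X,T\ge1$,
\begin{equation}\label{eighth}
\sum_{q\le X}\ \sumstar_{\chi\bmod q}\int_{-T}^T
|L(\tfrac12+iv,\chi)|^8\,dv\ll(XT)^{2+\epsilon}.
\end{equation}

\section{The functional equation}

\noindent In this section $\chi$ is even and primitive modulo $q\in[Q,2Q]$, we
have $|t|\le\LL$, and $\delta>0$ is fixed.

\begin{lemma}\label{long} If a weight $W$ vanishes on $[0,1+\delta]^k$, then
$D_W(\chi,t)$ is negligible. If $W=1$ on this cube, then
$D_W(\chi,t)-L(\frac12+it,\chi)^k$ is negligible.
\end{lemma}

\begin{proof} Suppose that $f$ is supported in $[N/2,2N]$, with
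$N\ge Q^{1+\delta/3}$, and that $f^{(j)}\ll_j(\LL/N)^j$. Poisson summation gives
$\sum\chi(n)f(n)\ll_AN^{-A}$. Let $\omega(u)$ be smooth, equal to $1$ for
$u\le1+\delta/2$ and to $0$ for $u\ge1+\delta$. Under the first hypothesis we
have on $\R_+^k$
$$
W(u)=W(u)\sum_{l=1}^k(1-\omega(u_l))\prod_{m<l}\omega(u_m).
$$
In the $l$-th term we sum first over $n_l$, in smooth dyadic ranges, and the
first claim follows. In the same way, $L(\frac12+it,\chi)$ differs negligibly
from $\sum\chi(n)n^{-1/2-it}\omega(\log n/\LL)$. The second claim now follows
from the first, with $\delta/2$ in place of $\delta$.
\end{proof}

We write the functional equation as
$L(\frac12+i\tau,\chi)=\epsilon_\chi X_q(\tau)L(\frac12-i\tau,\overline\chi)$,
where
$$
X_q(\tau)=\Big(\frac q\pi\Big)^{-i\tau}
\frac{\Gamma(\frac14-\frac{i\tau}2)}{\Gamma(\frac14+\frac{i\tau}2)}.
$$
This is holomorphic for $\im\tau\ge0$, and it is $O_B((q(1+|\tau|))^B)$ on the
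line $\im\tau=B\ge0$. For real $\tau$ it has modulus one, and its logarithmic
derivative is $-i\LL+O(\log(2+|\tau|))$. So for real $\xi,\xi'$,
\begin{equation}\label{XX}
X_q\Big(t+\frac\xi\LL\Big)\overline{X_q\Big(t+\frac{\xi'}\LL\Big)}
=e^{-i\xi+i\xi'}+O\Big((1+|\xi|+|\xi'|)^2\frac{\log\LL}\LL\Big).
\end{equation}

\begin{lemma}\label{FE} Suppose that $u_l\ge\beta_l$ on $\supp W$ for
$1\le l\le j$, and write
$$
W(u)=\int_{\R^j}W_\xi(u_{j+1},\dots,u_k)\,
e^{-i(\xi_1u_1+\dots+\xi_ju_j)}\,d\xi.
$$
Let $\rho_l$ be a real weight on $\R$ equal to $1$ on $[0,1-\beta_l+\delta]$,
and put $\rho_\xi(u_1,\dots,u_j)=\prod_l\rho_l(u_l)e^{-i\xi_lu_l}$. Then, with a
negligible error,
$$
D_W=\epsilon_\chi^j\int_{\R^j}\prod_{l\le j}X_q\Big(t+\frac{\xi_l}\LL\Big)\,
\overline{D_{\rho_\xi}}\,D_{W_\xi}\,d\xi.
$$
\end{lemma}

\begin{proof} The function $W_\xi$ is entire in $\xi$ and decays rapidly on
horizontal lines. Expanding the Dirichlet series on $\im\xi_l=-\LL$ shows that
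$$
D_W=\int D_{W_\xi}\prod_{l\le j}L(\tfrac12+it+i\xi_l/\LL,\chi)\,d\xi.
$$
Move to $\im\xi_l=\LL$, apply the functional equation, and expand again. The
coefficient of $\epsilon_\chi^j\prod_l\overline\chi(n_l)n_l^{-1/2+it}$ is
$$
\int D_{W_\xi}\prod_{l\le j}X_q(t+\xi_l/\LL)\,n_l^{i\xi_l/\LL}\,d\xi.
$$
On the lines $\im\xi_l=B_l\LL$, with any fixed $B_l\ge1$, this is
$\ll Q^{C}\prod_l(Q^{1-\beta_l}\LL/n_l)^{B_l}$, where $C$ depends only on $W$.
We may therefore insert $\prod_l\rho_l(\log n_l/\LL)$ at negligible cost. We
then return to real $\xi$.
\end{proof}

\section{The Vandermonde operator and the diagonal terms}

\noindent Let $\Delta(\partial)=\prod_{l<m}(\partial/\partial u_l-
\partial/\partial u_m)$. To a smooth function $W$ we attach the smooth
antisymmetric function
$$
F_W(u)=\frac{\Delta(u)}{C_k}\int_{U(k)}W(u^g)\,dg.
$$
By \eqref{nu},
\begin{equation}\label{nuF}
\int W(x)\overline{W'(y)}\,d\nu=k!\int_{[0,1]^k}F_W\overline{F_{W'}}\,du.
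\end{equation}
The formula of Harish-Chandra \cite{HC} and Itzykson and Zuber \cite{IZ} states
that
\begin{equation}\label{HCIZ}
F_W(u)=\frac{\det(e^{s_lu_m})}{k!\,\Delta(s)}\qquad
\text{when } W(u)=e^{s\cdot u}.
\end{equation}

\begin{lemma}\label{FW}
{\rm (i)} If $W$ is a weight, then $\Delta(\partial)F_W$ is the symmetrization
of $W$.

{\rm (ii)} If $F$ is an antisymmetric weight and $W=\Delta(\partial)F$, then
$F_W=F$.

{\rm (iii)} If $u\in\R_+^k$ and $F_W(u)\ne0$, then some $x\in\R_+^k\cap\supp W$
has $S(x)=S(u)$ and $\sigma(x)\ge\sigma(u)$.
\end{lemma}

\begin{proof} Parts (i) and (ii) follow from \eqref{HCIZ} by Fourier inversion.
The vector $u^g$ is the image of $u$ under the doubly stochastic matrix
$(|g_{lm}|^2)$, so it is a convex combination of permutations of $u$. Since
$\sigma$ is symmetric and concave, this gives (iii).
\end{proof}

\begin{lemma}\label{swap} The measure $\nu$ is supported on $S(x)=S(y)$. It is
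invariant under permuting the coordinates of $x$ or of $y$, and under every
$j$-swap.
\end{lemma}

\begin{proof} Only the invariance under the $1$-swap needs an argument. By
\eqref{nuF} and \eqref{HCIZ}, on expanding the two determinants,
$$
K(z,w):=\int e^{z\cdot x+w\cdot(\mathbf 1-y)}\,d\nu
=\frac{1}{\Delta(z)\Delta(-w)}
\det\Big(\frac{e^{w_m}-e^{z_l}}{w_m-z_l}\Big),
$$
where $\mathbf 1=(1,\dots,1)$. Put $p(s)=\prod_l(s-z_l)(s-w_l)$. The $(l,m)$
entry of the matrix is
$$
\frac1{2\pi i}\oint\prod_{a\ne l}(s-z_a)\prod_{b\ne m}(s-w_b)\,
\frac{e^s\,ds}{p(s)},
$$
taken around a large circle. The coefficients of the $k$ polynomials
$\prod_{a\ne l}(s-z_a)$ form a matrix of determinant $\pm\Delta(z)$, and
likewise for $w$. Hence
$$
K(z,w)=\pm\det\Big(\frac1{2\pi i}\oint\frac{s^{a+b}e^s}{p(s)}\,ds
\Big)_{0\le a,b<k},
$$
with a sign depending only on $k$. This is unchanged when $z_1$ and $w_1$ are
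exchanged. So $\nu$ and its image under the $1$-swap have the same Laplace
transform.
\end{proof}

For a weight $F$ we abbreviate
$$
\mu_F=\lambda_{\Delta(\partial)F},\qquad E_F=D_{\Delta(\partial)F}.
$$
Put $\tau_\alpha(n)=\sum_{n_1\cdots n_k=n}n_1^{-\alpha_1}\cdots n_k^{-\alpha_k}$
and $\widetilde F(s)=(2\pi i)^{-k}\int F(u)e^{s\cdot u}du$. Laplace inversion,
on any vertical lines, gives
\begin{equation}\label{muF}
\mu_F(n)=\int\widetilde F(s)\Delta(-s)\tau_{s/\LL}(n)\,ds.
\end{equation}

\begin{lemma}\label{diag} For antisymmetric weights $F,G$ and fixed $q_0$,
$$
\LL^{-k^2}\sum_{(n,q_0)=1}\frac{\mu_F(n)\overline{\mu_G(n)}}n\to
a_k(q_0)\,k!\int_{\R_+^k}F\overline G\,du.
$$
\end{lemma}

\begin{proof} Apply \eqref{muF} to $F$ and to $\overline G$, with variables
$s_l$ and $s_m'$ of real part $1$. The sum over $n$ becomes
$$
\sum_{(n,q_0)=1}\frac{\tau_{s/\LL}(n)\tau_{s'/\LL}(n)}n
=\mathcal A\Big(\frac s\LL,\frac{s'}\LL\Big)
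\prod_{l,m}\zeta\Big(1+\frac{s_l+s_m'}\LL\Big),
$$
where the Euler product $\mathcal A$ is continuous at the origin and takes the
value $a_k(q_0)$ there. The left side is at most
$\sum d_k(n)^2n^{-1-2/\LL}\ll\LL^{k^2}$ in modulus. So after dividing by
$\LL^{k^2}$ we may pass to the limit under the integrals. Cauchy's determinant
formula gives
$$
\frac{\Delta(-s)\Delta(-s')}{\prod_{l,m}(s_l+s_m')}
=\det\Big(\frac1{s_l+s_m'}\Big)
=\sum_{\pi}\operatorname{sgn}(\pi)\int_{\R_+^k}
e^{-s\cdot u-s'\cdot\pi u}\,du,
$$
where $\pi$ runs over permutations of the coordinates. The limit is therefore
$a_k(q_0)\sum_\pi\operatorname{sgn}(\pi)\int_{\R_+^k}F(u)
\overline{G(\pi u)}\,du$, and all $k!$ terms are equal.
\end{proof}

\section{First steps towards Theorem 1}

\noindent We shall reduce the theorem to the following case, in which only the
diagonal contributes.

\begin{proposition}\label{core} Let $\eta>0$, and let $F,G$ be antisymmetric
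weights. Suppose that $S\le2-\eta$ on $\supp G$, and that
\begin{equation}\label{hyp}
\max_lu_l\le1-\eta\quad\text{and}\quad S(u)+\sigma(u)\le2-\eta
\qquad\text{on }\supp F.
\end{equation}
Then $\langle E_F,E_G\rangle\to k!\int_{\R_+^k}F\overline G\,du$.
\end{proposition}

We assume this for the rest of the section.

\begin{proposition}\label{short} Formula \eqref{goal} holds if $S+\sigma<2$ on
$\R_+^k\cap\supp W$ and $S<2$ on $\R_+^k\cap\supp W'$.
\end{proposition}

\begin{proof} By Lemma \ref{FW}(iii), we may multiply $F_W$ and $F_{W'}$ by
symmetric cutoff functions, without changing them on $\R_+^k$, so as to obtain
antisymmetric weights $F$ and $G$ with $S+\sigma<2$ on $\supp F$ and $S<2$ on
$\supp G$. By Lemma \ref{FW}(i) we have $D_W=E_F$ and $D_{W'}=E_G$.

Let $\delta>0$. Take smooth functions $0\le\omega_\pm\le1$ on $\R$, where
$\omega_-$ drops from $1$ to $0$ across $[1-2\delta,1-\delta]$, and $\omega_+$
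does so across $[1+\delta,1+2\delta]$. Write $F=F_1+F_2+F_3$, with
$$
F_1=F\prod_l\omega_-(u_l),\qquad F_1+F_2=F\prod_l\omega_+(u_l).
$$
The function $\Delta(\partial)F_3$ vanishes on $[0,1+\delta]^k$, so $E_{F_3}$ is
negligible by Lemma \ref{long}. By \eqref{LSW} and Lemma \ref{diag}, we have
$\|E_G\|\ll1$ and
$$
\limsup\|E_{F_2}\|^2\ll\int_{\R_+^k}|F_2|^2\,du\ll\delta,
$$
with constants independent of $\delta$. Proposition \ref{core} applies to $F_1$
and $G$. Thus
$$
\langle D_W,D_{W'}\rangle=k!\int_{\R_+^k}F_1\overline G\,du
+O(\delta^{1/2})+o(1).
$$
Now let $\delta\to0$ and use \eqref{nuF}.
\end{proof}

We deduce Theorem \ref{main}. Split $W$ and $W'$ by a fine partition of unity. A
piece whose support misses $[0,1]^k$ contributes nothing in the limit to either
side of \eqref{goal}, by Lemma \ref{long}. By compactness it is then enough to
prove the following. For each admissible $(x,y)$ there is a $\delta>0$ such that
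\eqref{goal} holds whenever $W$ and $W'$ are supported within $\delta$ of $x$
and $y$ respectively, in every coordinate.

Suppose first that $S(x)\ne S(y)$. For small $\delta$, the relation
$\lambda_W(m)\lambda_{W'}(n)\ne0$ forces $|\log(m/n)|\gg\LL$. The integral over
$t$ is then negligible, and the right side of \eqref{goal} is zero.

Otherwise \eqref{adm} holds for some $j$-swap $(x',y')$. Exchanging $W$ and $W'$
if necessary, we may assume that $S(x')+\sigma(x')<2$, and then $S(y')<2$ too.
Apply Lemma \ref{FE} to $W$ and to $W'$, with cutoffs $\rho_l$ and $\rho_l'$
vanishing beyond $1-x_l+3\delta$ and $1-y_l+3\delta$. The root numbers cancel.
Up to a negligible error we obtain
$$
D_W\overline{D_{W'}}=\iint\prod_{l\le j}X_q\Big(t+\frac{\xi_l}\LL\Big)
\overline{X_q\Big(t+\frac{\xi_l'}\LL\Big)}\,
D_U\overline{D_{U'}}\,d\xi\,d\xi',
$$
where $U=\rho'_{\xi'}\otimes W_\xi$ and $U'=\rho_\xi\otimes W'_{\xi'}$. On
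$\supp U$ we have $u_l\le x_l'+3\delta$ for all $l$, and on $\supp U'$ we have
$u_l\le y_l'+3\delta$. Both $S$ and $\sigma$ are non-decreasing in each
coordinate, so for small $\delta$ Proposition \ref{short} applies to $U$ and
$U'$. Moreover \eqref{LSW} gives $\|D_U\|\|D_{U'}\|\ll_A(1+|\xi|+|\xi'|)^{-A}$.
By \eqref{XX} and dominated convergence,
$$
\langle D_W,D_{W'}\rangle\to\iint e^{-i\sum_l(\xi_l-\xi_l')}
\int U(u)\overline{U'(v)}\,d\nu(u,v)\,d\xi\,d\xi'.
$$
By Fourier inversion the right side is $\int W(u')\overline{W'(v')}\,d\nu(u,v)$,
where $(u',v')$ is the $j$-swap of $(u,v)$. Here we used that the cutoffs equal
$1$ wherever this integrand is non-zero in $[0,1]^{2k}$. Lemma \ref{swap} now
gives \eqref{goal}.

It remains to prove Proposition \ref{core}.

\section{Passing to Farey fractions}

\noindent Let $z$ and $Z$ be large fixed numbers, and put $P=\prod_{p\le z}p$.
We factor $q=q_0q_1$, where $q_0$ is composed of primes dividing $P$, and
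$(q_1,P)=1$. The letters $q_0,q_1$ always denote numbers of these two kinds. Put
$$
\mathcal R=\frac{\log z}z+\sum_{q_0>Z}\frac1{q_0}.
$$
This can be made arbitrarily small by choosing first $z$ and then $Z$.

\begin{lemma}\label{toadd} Let $b_n,c_n\ll d_k(|n|)|n|^{-1/2}$ be supported on
$0<|n|\le Q^{2-\eta}$. Then
\begin{multline*}
\sum_q\Psi\Big(\frac qQ\Big)\sumstar_{\chi\bmod q}
\sum_{m,n}b_m\overline{c_n}\,\chi(m)\overline\chi(n)\\
=\sum_{q_0\le Z}\ \sumstar_{\psi\bmod q_0}\sum_{q_1}
\Psi\Big(\frac{q_0q_1}Q\Big)\sumstar_{h\bmod q_1}
\widehat{b\psi}\Big(\frac h{q_1}\Big)
\overline{\widehat{c\psi}\Big(\frac h{q_1}\Big)}
+O\big((\mathcal R+o(1))Q^2\LL^{k^2}\big).
\end{multline*}
The implied constant is independent of $z$ and $Z$.
\end{lemma}

\begin{proof} There are $O_z(\LL^z)$ values of $q_0\le2Q$. So by \eqref{LS} with
$d=q_0$, the terms with $q_0>Z$ are acceptable.

Fix $q_0\le Z$ and write $\chi=\psi\chi_1$, with $\psi$ and $\chi_1$ primitive
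modulo $q_0$ and $q_1$. Put $a=b\psi$, and regard $\widehat a(h/q_1)$ as a
function on $(\mathbb Z/q_1)^\times$ with counting measure. Let $\Pi$ be the
orthogonal projection onto the span of the primitive characters. Gauss sums show
that
$$
\sumstar_{\chi_1\bmod q_1}\Big|\sum_na_n\chi_1(n)\Big|^2
=\frac{\phi(q_1)}{q_1}\|\Pi\widehat a\|_2^2.
$$
For $p\mid q_1$, let $\Pi_p$ be the average over the kernel of reduction modulo
$q_1/p$. Every imprimitive character is fixed by some $\Pi_p$, and so
\begin{equation}\label{defect}
0\le\|\widehat a\|_2^2-\frac{\phi(q_1)}{q_1}\|\Pi\widehat a\|_2^2
\le\sum_{p\mid q_1}\Big(\frac{\|\widehat a\|_2^2}p
+\|\Pi_p\widehat a\|_2^2\Big).
\end{equation}
The middle expression is a non-negative Hermitian form. By Cauchy's inequality
it therefore suffices to treat $b=c$.

Let $a^{(p)}$ be the restriction of $a$ to multiples of $p$. If $p^2\mid q_1$,
then $\Pi_p\widehat a=\widehat{a^{(p)}}$. If $p\,\|\,q_1$, write
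$h/q_1\equiv h'/q'+h''/p \pmod 1$ with $q'=q_1/p$. Then
$$
\Pi_p\widehat a\Big(\frac h{q_1}\Big)=\frac1{p-1}
\Big(p\,\widehat{a^{(p)}}\Big(\frac h{q_1}\Big)
-\widehat a\Big(\frac{h'}{q'}\Big)\Big).
$$
We have $\sum|a_n|^2\ll\LL^{k^2}$ and $\sum|a^{(p)}_n|^2\ll\LL^{k^2}/p$. Hence
by \eqref{LS} the sum of \eqref{defect} over $q_1\le2Q/q_0$ is
$$
\ll\sum_{z<p\le2Q}\Big(Q^{2-\eta}+\frac{Q^2}{q_0^2p}\Big)\frac{\LL^{k^2}}p
\ll\Big(Q^{2-\eta}\LL+\frac{Q^2}{q_0^2z}\Big)\LL^{k^2}.
$$
Finally sum over $\psi$ and $q_0\le Z$, using $\sum1/q_0\ll\log z$.
\end{proof}

\begin{lemma}\label{farey} Fix $q_0$. Let $1\le M\le Q^2$ and $1\le H<Q$. Let
$\mathfrak M$ be the set of $\theta$ modulo $1$ such that $|r\theta-h|\le H/Q$
for some integers $h$ and $1\le r\le HM/Q$. If $T$ is a trigonometric polynomial
of degree at most $M$, then
$$
\sum_{q_1}\Psi\Big(\frac{q_0q_1}Q\Big)\sumstar_{h\bmod q_1}
T\Big(\frac h{q_1}\Big)
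=\gamma Q^2\int_0^1T
+O\Big(Q^2\int_{\mathfrak M}|T|+\frac{Q^2\LL}H\int_0^1|T|\Big).
$$
Here $\gamma=\lim Q^{-2}\sum_{q_1}\Psi(q_0q_1/Q)\phi(q_1)$, and the implied
constant may depend on $z$ and $q_0$.
\end{lemma}

\begin{proof} Take a Schwartz function $\kappa$ whose Fourier transform is $1$
on $[-1,1]$. The left side equals $\int_0^1T\Omega$, where
$$
\Omega(\theta)=M\sum_{q_1}\sum_{\substack{h\in\mathbb Z\\(h,q_1)=1}}
\Psi\Big(\frac{q_0q_1}Q\Big)\kappa\Big(M\Big(\theta-\frac h{q_1}\Big)\Big).
$$
The fractions are $(2Q)^{-2}$-spaced, so $\Omega\ll Q^2$ everywhere.

Put $J(x,y)=\Psi(q_0x)\kappa(y/x)$, a Schwartz function vanishing near the
origin. For $j\mid P$ consider the lattice
$$
\Gamma_j=\{(r/Q,\,M(r\theta-h)/Q):\ r\in j\mathbb Z,\ h\in\mathbb Z\},
$$
of covolume $jM/Q^2$. By M\"obius inversion,
$$
\Omega(\theta)=M\sum_{j\mid P}\mu(j)\sum_{(d,P)=1}\mu(d)
\sum_{v\in d\Gamma_j}J(v).
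$$
For any lattice $\Gamma\subset\R^2$ with successive minima $m_1\le m_2$ we have
\begin{equation}\label{lattice}
\sum_{v\in\Gamma}J(v)-\frac{\int J}{\operatorname{covol}\Gamma}
\ll\min(m_1^{-1},m_1^{-2}).
\end{equation}
Indeed, if $m_1\ge1$ then both terms are $O(m_1^{-2})$. If $m_1<1$ we use Poisson
summation. The covolume is $\asymp m_1m_2$, and the dual lattice has
$O(Xm_2+X^2m_1m_2)$ non-zero vectors of length at most $X$, so the difference is
$O(m_1^{-1})$.

If $\theta\notin\mathfrak M$, every non-zero vector of $d\Gamma_j$ has length at
least $dHM/Q^2$. Summing \eqref{lattice} over $d$ and $j$, we find
$$
\Omega(\theta)=Q^2\prod_{p\le z}\Big(1-\frac1p\Big)
\prod_{p>z}\Big(1-\frac1{p^2}\Big)\int x\Psi(q_0x)\,dx
+O\Big(\frac{Q^2\LL}H\Big).
$$
The coefficient of $Q^2$ in the main term is $\gamma$, by the usual mean value
of $\phi$.
\end{proof}

\section{Estimating the major arcs}

\noindent Fix a smooth function $V$, supported in $[\frac12,2]$, such that
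$\sum_NV(x/N)=1$ for $x\ge1$, where $N$ runs over $1,2,4,\dots$. Let
$\widetilde V$ be its Mellin transform.

\begin{proposition}\label{major} Let $F$ be a weight satisfying \eqref{hyp}, and
let $|t|\le\LL$. Put
$$
f(n)=\mu_F(n)n^{-1/2-it}V(n/N)\quad(n\ge1),\qquad R=NQ^{-1+\eta/10}.
$$
Then
\begin{equation}\label{arcs}
\sum_{r\le R}\ \sumstar_{h\bmod r}\int_{|\beta|\le R/(rN)}
\Big|\widehat f\Big(\frac hr+\beta\Big)\Big|^2d\beta\ll Q^{-\eta/4}.
\end{equation}
\end{proposition}

\begin{proof} Since $F$ is not required to be antisymmetric, we may use a
partition of unity and assume that $\supp F$ has diameter at most $\eta/(8k)$.
Relabel the variables so that $u_5,\dots,u_k$ are the smallest coordinates at
some point of $\supp F$. Let $m_l$ be the maximum of $u_l$ on $\supp F$, and put
$Y=Q^{m_5+\dots+m_k}$. We may assume that $f\ne0$ and $R\ge1$. Then \eqref{hyp}
gives
\begin{equation}\label{NY}
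0\le m_l\le1-\eta,\qquad NY\le Q^{2-\eta/2}.
\end{equation}

Sorting $n$ according to $d=(n,r)$, we have
$$
\widehat f\Big(\frac hr+\beta\Big)=\sum_{d\ell=r}\frac1{\phi(\ell)}
\sum_{\chi\bmod\ell}\mathfrak g(\overline\chi)\chi(h)S_{d,\chi}(\beta),
$$
where $\mathfrak g$ is the Gauss sum and
$S_{d,\chi}(\beta)=\sum_mf(dm)\chi(m)e(dm\beta)$. Let $\chi$ be induced by the
primitive character $\chi^*\pmod{\ell^*}$, and write $\ell=j\ell^*$. Then
$|\mathfrak g(\overline\chi)|^2\le\ell^*$. By Cauchy's inequality in $d$ and
orthogonality,
$$
\sumstar_{h\bmod r}\Big|\widehat f\Big(\frac hr+\beta\Big)\Big|^2
\ll Q^\epsilon\sum_{dj\ell^*=r}\frac dj\ \sumstar_{\chi^*\bmod\ell^*}
|S_{d,\chi}(\beta)|^2.
$$

Next we pass from $\beta$ to a multiplicative variable. Put $T=Q^\epsilon R/r$
and
$$
C(\tau)=\sum_mf(dm)\chi(m)(dm/N)^{-i\tau}.
$$
Let $V_1$ be smooth, supported in $[\frac14,4]$, and equal to $1$ on
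$[\frac12,2]$. For $|\beta|\le R/(rN)$, integration by parts shows that the
Mellin transform of $V_1(x)e(N\beta x)$ at $i\tau$ is $O_A(Q^{-A}\tau^{-2})$
when $|\tau|>T$. So by Mellin inversion, with a negligible error,
$$
S_{d,\chi}(\beta)=\int_0^\infty V_1(x)e(N\beta x)
\Big(\frac1{2\pi}\int_{-T}^TC(\tau)x^{i\tau}d\tau\Big)\frac{dx}x.
$$
We apply Plancherel's theorem twice. Apart from a negligible term, the left side
of \eqref{arcs} is
\begin{equation}\label{toC}
\ll\frac{Q^\epsilon}N\sum_{dj\ell^*\le R}\frac dj\
\sumstar_{\chi^*\bmod\ell^*}\int_{-T}^T|C(\tau)|^2d\tau,
\qquad T=\frac{Q^\epsilon R}{dj\ell^*}.
\end{equation}

Substituting $s=\LL\alpha$ in \eqref{muF}, we write
$$
\mu_F(n)=\int_{\re\alpha=0}\mathcal F(\alpha)\Delta(\alpha)
\tau_\alpha(n)\,d\alpha.
$$
Here $\mathcal F$ is entire, and for $0\le\re\alpha_l\le1$ it satisfies
$$
\mathcal F(\alpha)\ll_AQ^{\epsilon+\sum_lm_l\re\alpha_l}(1+|\alpha|)^{-A}.
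$$
Further,
$$
\sum_m\frac{\tau_\alpha(dm)\chi(m)}{m^s}
=\mathcal E(s,\alpha)\prod_{l=1}^kL(s+\alpha_l,\chi^*),
$$
where $\mathcal E$ is a product over the primes dividing $dj$. For
$\re s\ge\frac12$ and $\re\alpha_l\ge0$, its factor at $p$ is holomorphic and is
$O_k(d_k(p^a))$, where $p^a\,\|\,d$. Thus $\mathcal E\ll Q^\epsilon$ there. With
$s=\frac12+i(t+\tau)+w$ we have
$$
C(\tau)=\frac{N^{i\tau}}{2\pi i}\int_{\re\alpha=0}\int_{\re w=1}
\mathcal F(\alpha)\Delta(\alpha)\widetilde V(w)\frac{N^w}{d^s}
\mathcal E(s,\alpha)\prod_lL(s+\alpha_l,\chi^*)\,dw\,d\alpha.
$$
Move $w$ to the line $\re w=0$. Call the new integral $C_0(\tau)$, and the
contribution of the poles $C_1(\tau)$. Poles occur only when $\ell^*=1$.

In $C_0$ we move $\alpha_5,\dots,\alpha_k$ to real part $\frac12-\epsilon$,
crossing no pole, and bound the corresponding $L$-functions by convexity. This
gives
$$
C_0(\tau)\ll Q^\epsilon\Big(\frac Yd\Big)^{1/2}\int_{\R^4}
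\prod_{l=1}^4|L(\tfrac12+i(t+\tau+v_l),\chi^*)|\,\frac{dv}{(1+|v|)^A}.
$$
We use H\"older's inequality, and then \eqref{eighth} on dyadic ranges of
$\ell^*$. Since $\ell^*T=Q^\epsilon R/(dj)$, the contribution of $C_0$ to
\eqref{toC} is
$$
\ll\frac{Q^\epsilon}N\sum_{d,j}\frac dj\cdot\frac Yd\Big(\frac R{dj}\Big)^2
\ll Q^\epsilon\frac{YR^2}N\ll Q^{-3\eta/10+\epsilon},
$$
by \eqref{NY}.

For almost all $\alpha$ the poles are simple, and lie at $s=1-\alpha_l$. The
$l$-th of them contributes $N^{i\tau}$ times
$$
\int_{\re\alpha=0}\mathcal F(\alpha)\widetilde V(w_l)
\frac{N^{w_l}}{d^{1-\alpha_l}}\,\mathcal E(1-\alpha_l,\alpha)\,
\Delta(\alpha)\prod_{m\ne l}\zeta(1+\alpha_m-\alpha_l)\,d\alpha,
$$
where $w_l=\frac12-\alpha_l-i(t+\tau)$. The factor $\Delta(\alpha)$ cancels the
poles of these zeta-functions; this is the purpose of the Vandermonde operator.
We may therefore move $\alpha_l$ alone to real part $\frac14$. Since
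$m_l\le1-\eta$, we get
$$
C_1(\tau)\ll Q^\epsilon\,\frac{N^{1/4}Q^{(1-\eta)/4}}{d^{3/4}(1+|t+\tau|)}.
$$
The contribution of $C_1$ to \eqref{toC} is then
$$
\ll Q^\epsilon\Big(\frac{Q^{1-\eta}}N\Big)^{1/2}\sum_{dj\le R}\frac1{d^{1/2}j}
\ll Q^\epsilon\Big(\frac{RQ^{1-\eta}}N\Big)^{1/2}=Q^{-9\eta/20+\epsilon}.
$$
This proves \eqref{arcs}.
\end{proof}

\section{Completion of the proof of Theorem 1}

\noindent We now prove Proposition \ref{core}. For integers $n\ne0$ of either
sign put
$$
b_n=\mu_F(|n|)|n|^{-1/2-it},\qquad c_n=\mu_G(|n|)|n|^{-1/2-it}.
$$
Then $\sum b_n\chi(n)$ equals $2E_F(\chi,t)$ for even $\chi$, and vanishes for
odd $\chi$. So $4\mathcal N\langle E_F,E_G\rangle$ is the integral against
$\Phi(t)$ of the left side of Lemma \ref{toadd}. That lemma applies uniformly in
$t$.

Fix $q_0\le Z$ and $\psi$. Split $b$ and $c$ into pieces $b^N$ and $c^{N'}$ by
inserting $V(|n|/N)$ and $V(|n|/N')$. Put $H=Q^{\eta/30}$. Pairs with
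$N'/N\notin[H^{-1},H]$ become negligible on integrating over $t$, and they
contain no diagonal terms. For the other pairs, and for $|t|\le\LL$, we apply
Lemma \ref{farey} with
$$
T=\widehat{b^N\psi}\ \overline{\widehat{c^{N'}\psi}},\qquad M=4NH.
$$

The sum $\widehat{b^N\psi}(\theta)$ is a linear combination, with bounded
coefficients, of the sums $\widehat f(\pm\theta+a/q_0)$ for $a\bmod q_0$, where
$f$ is as in Proposition \ref{major}. If $\theta\in\mathfrak M$, then each point
$\theta'=\pm\theta+a/q_0$ satisfies
$$
|r\theta'-h|\le q_0H/Q\le R/N\quad\text{for some }h\text{ and some }
1\le r\le q_0HM/Q\le R.
$$
After dividing by $(h,r)$ we see that $\theta'$ lies on one of the arcs in
\eqref{arcs}. Hence $\int_{\mathfrak M}|\widehat{b^N\psi}|^2\ll Q^{-\eta/4}$.
For $c^{N'}\psi$ we use only Parseval's identity. By Cauchy's inequality, the
error terms of Lemma \ref{farey} are $O(Q^{2-\eta/30+\epsilon})$, even after
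summing over $N$ and $N'$.

The main terms add up to
$$
2\gamma Q^2\sum_{\substack{n\ge1\\(n,q_0)=1}}
\frac{\mu_F(n)\overline{\mu_G(n)}}n,
$$
which is evaluated in Lemma \ref{diag}. Let $\phi^*(q)$ be the number of
primitive characters modulo $q$. We conclude that
$$
\langle E_F,E_G\rangle=
\frac{\frac12\sum_{q_0\le Z}\sum_{q_1}\Psi(q_0q_1/Q)\phi^*(q_0)\phi(q_1)a_k(q_0)}
{\sum_q\Psi(q/Q)\phi^\flat(q)a_k(q)}\
k!\int_{\R_+^k}F\overline G\,du+O(\mathcal R)+o(1).
$$
Now $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$, and
$$
\phi^*(q)a_k(q)=\phi^*(q_0)\phi(q_1)a_k(q_0)
+O\Big(q\sum_{p\mid q_1}\frac1p\Big).
$$
So the quotient above is $1+O(\mathcal R)+o(1)$. Since $\mathcal R$ is
arbitrarily small, Proposition \ref{core} follows. By \S5, this proves Theorem
\ref{main}. \qed

\section{Deduction of Corollary 1}

\noindent Take $k=5$, so that $\sigma$ is the smallest coordinate. Let
$\mathcal G$ be the open set of $y\in(0,1)^5$ whose coordinates, arranged in
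decreasing order, satisfy
\begin{equation}\label{G}
y_1+y_2-y_4-y_5>1+2\min(1-y_1,y_5).
\end{equation}

\begin{lemma}\label{good} If $x\in[0,1]^5$ and $y\in\mathcal G$, then $(x,y)$ is
admissible.
\end{lemma}

\begin{proof} We may assume that $S(x)=S(y)$, and that both vectors are in
decreasing order. The $j$-swap satisfies
$$
S(x')\le s_j:=j-(y_1+\dots+y_j)+(1-j/5)S(y).
$$
For $j=2$ and $j=3$ we also have $\sigma(x')\le1-y_1$ and $\sigma(y')\le y_5$.
By \eqref{G},
$$
s_2+s_3=5-(y_1+y_2-y_4-y_5)<4-2\min(1-y_1,y_5).
$$
So \eqref{adm} holds for at least one of these two values of $j$.
\end{proof}

\begin{lemma}\label{mass} We have
$$
\int_{[0,1]^5\setminus\mathcal G}\Delta(y)^2\,dy
\le\frac{9016}{938223}\int_{[0,1]^5}\Delta(y)^2\,dy,
$$
and the fraction is less than $0.0097$.
\end{lemma}

\begin{proof} We work in the region $1\ge y_1\ge\dots\ge y_5\ge0$. The integral
of $\Delta^2$ over this region is the determinant of the $5\times5$ Hilbert
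matrix, namely $1/266716800000$. Let $I$ be the integral over the part outside
$\mathcal G$.

Put $r=y_1-y_5$, write $y_l=y_5+rv_l$ for $l=2,3,4$, and let $\tau=v_2-v_4$.
Then
$$
\Delta(y)^2\,dy=r^{23}\Delta(1,v_2,v_3,v_4,0)^2\,dv\,dr\,dy_5.
$$
When \eqref{G} fails, both $y_5$ and $1-r-y_5$ are at least $(r+r\tau-1)/2$.
This confines $y_5$ to a set of measure at most $\max(0,2-(2+\tau)r)$, and
$$
\int_0^1r^{23}\max(0,2-(2+\tau)r)\,dr=\frac1{300}\Big(1+\frac\tau2\Big)^{-24}.
$$
Since $v_3(1-v_3)\le\frac14$ and $v_2(1-v_4)\le\frac14(1+\tau)^2$, we have
$$
\Delta(1,v_2,v_3,v_4,0)^2\le\frac{\tau^2(1+\tau)^4}{256}\,
v_4^2(1-v_2)^2(v_2-v_3)^2(v_3-v_4)^2.
$$
For fixed $\tau$, the integrals over $v_3$ and $v_4$ give $\tau^5/30$ and
$(1-\tau)^5/30$. Therefore
$$
I\le\frac1{69120000}\int_0^1\tau^7(1-\tau)^5(1+\tau)^4
\Big(1+\frac\tau2\Big)^{-24}d\tau.
$$
The substitution $\tau=2v/(3-v)$ turns the last integral into
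\begin{align*}
\frac{2^8}{3^{18}}\int_0^1v^7(1-v)^5(9-v^2)^4(3-v)^2\,dv
&\le\frac{2^8}{3^{10}}\int_0^1v^7(1-v)^5(3-v)^2\,dv\\
&=\frac{2^8}{3^{10}}\cdot\frac{207}{360360}.
\end{align*}
Multiplying out gives $266716800000\,I\le9016/938223$.
\end{proof}

Let $W$ be a weight equal to $1$ on $[0,2]^5$. By Lemma \ref{long}, $D_W$
differs negligibly from $L^5=L(\frac12+it,\chi)^5$ for $|t|\le\LL$. On $[0,1]^5$
we have $F_W=\Delta/C_5$. Let $0\le\varphi\le1$ be a symmetric weight supported
in $\mathcal G$, and put
$$
W'=\Delta(\partial)(\varphi\Delta)/C_5.
$$
Then $\supp W'\subset\mathcal G$, and $F_{W'}=\varphi\Delta/C_5$ by Lemma
\ref{FW}(ii). By Lemma \ref{good}, Theorem \ref{main} applies to both of the
pairs $(W,W')$ and $(W',W')$. Expanding $\|L^5-D_{W'}\|^2\ge0$ and using
\eqref{nuF}, we obtain
$$
\liminf\|L^5\|^2\ge\frac{5!}{C_5^2}\int_{[0,1]^5}
(2\varphi-\varphi^2)\Delta^2\,dy.
$$
Let $\varphi$ increase to the indicator function of $\mathcal G$. The mass of
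$\nu$ is $g_5/25!$, so Lemma \ref{mass} gives
\begin{equation}\label{final}
\liminf\|L^5\|^2\ge0.9903\,\frac{g_5}{25!}.
\end{equation}

It remains to choose $\Phi$ and $\Psi$. The function
$\Phi_0(t)=|\Gamma(\frac14+\frac{it}2)|^{10}$ is positive, continuous, bounded
and integrable, and $\Phi_0(t)\gg e^{-8|t|}$. Restrict $(1-\delta)\Phi_0$ to
$[-1/\delta,1/\delta]$, and convolve it with a Gaussian of mass one. If the
Gaussian is narrow enough, the result is a function $\Phi\le\Phi_0$ of the kind
required in \S2, and $\int\Phi\to\int\Phi_0$ as $\delta\to0$. Let $\Psi\le1$
approximate the indicator function of $[1,2]$. Apply \eqref{final} with $Q$
replaced by $Q/2,\dots,Q/2^J$, for a large fixed $J$, and discard the remaining
moduli by positivity. These approximations lose an arbitrarily small proportion
of the main term. Since $0.9903>0.99$, Corollary \ref{cor} follows. \qed

\begin{thebibliography}{99}

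\bibitem{BTB} S. Baluyot and C. L. Turnage-Butterbaugh, \emph{Twisted $2k$th
moments of primitive Dirichlet $L$-functions: beyond the diagonal},
arXiv:2205.00641.

\bibitem{BF} R. de la Bret\`eche and D. Fiorilli, \emph{Major arcs and moments
of arithmetical sequences}, arXiv:1611.08312.

\bibitem{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic
polynomials from classical groups}, Comm. Math. Phys. 265 (2006).

\bibitem{CL} V. Chandee and X. Li, \emph{The eighth moment of Dirichlet
$L$-functions}, Adv. Math. 259 (2014).

\bibitem{CLMR1} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The
eighth moment of Dirichlet $L$-functions II}, arXiv:2307.13194.

\bibitem{CLMR2} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The
sixth moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and
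N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc.
91 (2005).

\bibitem{CG} J. B. Conrey and A. Ghosh, \emph{Mean values of the Riemann
zeta-function III}, Proceedings of the Amalfi Conference on Analytic Number
Theory (1992).

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth
power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).

\bibitem{DP} B. Durkan and T. Page, \emph{Amplified moments of the Riemann zeta
function}, arXiv:2606.27323.

\bibitem{HC} Harish-Chandra, \emph{Differential operators on a semisimple Lie
algebra}, Amer. J. Math. 79 (1957).

\bibitem{HS} A. J. Harper and K. Soundararajan, \emph{Lower bounds for the
variance of sequences in arithmetic progressions: primes and divisor functions},
arXiv:1602.01984.

\bibitem{Hux} M. N. Huxley, \emph{The large sieve inequality for algebraic
number fields II}, Proc. London Math. Soc. 21 (1970).

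\bibitem{IZ} C. Itzykson and J.-B. Zuber, \emph{The planar approximation II},
J. Math. Phys. 21 (1980).

\bibitem{KRRR} J. P. Keating, B. Rodgers, E. Roditty-Gershon and Z. Rudnick,
\emph{Sums of divisor functions in $\mathbb F_q[t]$ and matrix integrals},
arXiv:1504.07804.

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and
$\zeta(1/2+it)$}, Comm. Math. Phys. 214 (2000).

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The large sieve},
Mathematika 20 (1973).

\bibitem{RS} B. Rodgers and K. Soundararajan, \emph{The variance of divisor sums
in arithmetic progressions}, arXiv:1610.06900.

\bibitem{Saw} W. Sawin, \emph{A representation theory approach to integral
moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).

\bibitem{Sou} K. Soundararajan, \emph{Mean-values of the Riemann zeta-function},
Mathematika 42 (1995).

\end{thebibliography}
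\end{document}
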